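# Weight-monodromy for ramified coverings and torsion twists

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a finite extension of $\mathbb Q_p$, $X$ a smooth projective variety over $K$, and $Y\to X$ a smooth finite covering which is totally ramified along an ample divisor. We show that $H^i(Y)/H^i(X)$ satisfies Deligne's weight-monodromy conjecture for every $i$. Hence the conjecture passes from $X$ to every cyclic covering branched along a smooth ample divisor. Moreover, if $X$ is finite over an abelian variety $A$ of dimension $g$, the conjecture holds for the cohomology of $X$ twisted by all but $O(m^{2g-2})$ of the $m^{2g}$ characters of $A[m]$. No condition is imposed on the reduction of these varieties.

**Table of Contents**

Introduction
1. Defect of purity
2. Sums of line bundles
3. Parallelizing covering
4. Smooth affine variety
5. Ample divisor and defect
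6. Proof of Main Theorem

References

## Introduction

Let $K$ be a finite extension of $\mathbb Q_p$ and $\ell\ne p$ a prime. For a variety $Z$ over $K$, we write $H^i(Z)=H^i_{\text{ét}}(Z_{\bar K},\overline{\mathbb Q}_\ell)$ and $b_i(Z)=\dim H^i(Z)$. A lift of Frobenius decomposes $V=H^i(Z)$ into pieces $V_w$ of weight $w$, and the monodromy operator $N$ maps $V_w$ to $V_{w-2}$. Such a representation is *monodromy-pure of weight $i$* if
$$
N^k:V_{i+k}\longrightarrow V_{i-k}
$$
is bijective for all $k\ge1$. Deligne [De1] conjectured that $H^i(X)$ is monodromy-pure of weight $i$ whenever $X$ is smooth and projective.

The analogue in equal characteristic is a theorem [De2], [It1]. Over $K$, the conjecture is known for varieties with good reduction, for abelian varieties [Gr], for surfaces [RZ], [dJ], and for $p$-adically uniformized varieties [It2]. For hyper-Kähler varieties, see [IZ]. In [Sc], Scholze proved it for set-theoretic complete intersections in smooth projective toric varieties, and Wear [We] treated complete intersections in abelian varieties.

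Scholze's theorem includes the cyclic coverings of $\mathbb P^n$ branched along a smooth hypersurface. Our problem is to replace $\mathbb P^n$ by an arbitrary smooth projective variety. His method does not apply directly, because it approximates global equations in an ambient variety whose tilt is understood, and a general variety is not a complete intersection in such a space.

We say that a finite morphism $f:Y\to X$ is *totally ramified along* a divisor $D$ if every geometric point of $D$ has exactly one preimage.

**Main Theorem.** *Let $X$ be a connected smooth projective variety of dimension $n\ge1$ over $K$.*

(1) *Let $f:Y\to X$ be a finite surjective morphism from a smooth variety of pure dimension $n$, totally ramified along an effective ample divisor. Then $H^i(Y)/f^*H^i(X)$ is zero for $i\ne n$ and monodromy-pure of weight $n$ for $i=n$. In particular, the weight-monodromy conjecture holds for $Y$ if and only if it holds for $X$.*

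(2) *Let $a:X\to A$ be a finite morphism to an abelian variety of dimension $g$, and let $X_m\to X$ be the pull-back of $[m]:A\to A$. There is a constant $C$, depending only on $n$ and intersection numbers on $X$, with the following property. For every $m\ge1$ and all but at most $Cm^{2g-2}$ characters $\chi$ of $A[m](\bar K)$, the eigenspace $H^i(X_m)_\chi$ is zero for $i\ne n$, and $H^n(X_m)_\chi$ is monodromy-pure of weight $n$ and has dimension $(-1)^ne(X)$.*

Here $e(X)$ is the topological Euler characteristic, and the eigenspaces are representations of the absolute Galois group of $K(A[m])$.

For example, let $L$ be ample and let $s\in H^0(X,L^d)$ have smooth divisor. Then (1) applies to the covering $z^d=s$, whatever the reduction of $s$ is, and also when $p$ divides $d$. So the conjecture holds for all such coverings, and their iterates, over any product of curves, surfaces, abelian varieties and varieties with good reduction. The theorem does not settle Deligne's conjecture in general: it says nothing about $f^*H^i(X)$ in (1), or about the trivial character in (2).

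The proof goes as follows. Both assertions are reduced to the injectivity of $N^k$ on the weight $n+k$ part of $H^n_c(U)$, where $U$ is the complement of an ample divisor. By Artin's vanishing theorem, this injectivity holds if the nearby cycles of the affine models of $U$ are monodromy-pure. In equal characteristic, that is a theorem of Gabber [BB]. Over $K$, we use the following result, which is the earlier work closest to ours and our only perfectoid input.

**Theorem of Hansen and Zavyalov** ([HZ, Theorem 1.4.3]). *Let $\mathfrak X$ be an admissible formal $\mathcal O_K$-scheme whose rigid generic fiber admits an étale morphism to the closed unit polydisc of dimension $d$. Then the $j$-th graded piece of the monodromy filtration of the perverse sheaf $R\Psi_{\mathfrak X}\mathbb Q_\ell[d]$ is pure of weight $d+j$ for every $j$.*

The hypothesis forces the cotangent bundle to be trivial. We cannot arrange this by shrinking $U$, since the compactly supported cohomology of $U$ does not embed in that of an open subset. It does embed in that of a finite covering. We therefore construct a smooth finite covering of $U$ whose cotangent bundle is stably trivial.

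In §1 we introduce a numerical measure for the failure of purity. The covering is constructed in §2 and §3, and applied in §4. In §5 we bound the failure of purity by the Betti numbers of an ample divisor. The Main Theorem is deduced in §6.

## 1. Defect of purity

By a *representation* we mean a finite-dimensional continuous $\overline{\mathbb Q}_\ell$-representation of $\operatorname{Gal}(\bar K/K')$, with $K'/K$ finite, on which the eigenvalues of a lift $\Phi$ of geometric Frobenius are Weil numbers. The groups $H^i(Z)$ and $H^i_c(Z)$ are of this kind, by [dJ] and [RZ].

We fix a generator of $\mathbb Z_\ell(1)$ and regard $N$ as an endomorphism. Let $V_w$ be the sum of the generalized eigenspaces of $\Phi$ of weight $w$. We set
$$
\begin{aligned}
\kappa_n(V)&=\sum_{k\ge1}\dim\operatorname{Ker}(N^k:V_{n+k}\to V_{n-k}),\\
\gamma_n(V)&=\sum_{k\ge1}\dim\operatorname{Coker}(N^k:V_{n+k}\to V_{n-k}).
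\end{aligned}
$$
The weight filtration is canonical [De2, 1.7.5], so these numbers depend neither on $\Phi$ nor on $K'$. They are additive in direct sums. Both vanish exactly when $V$ is monodromy-pure of weight $n$.

**Lemma 1.1.**

(1) *For an exact sequence $0\to V'\to V\to V''\to0$ of representations,*
$$
\kappa_n(V')\le\kappa_n(V)\le\kappa_n(V')+\dim V''
\quad\text{and}\quad
\kappa_n(V'')\le\kappa_n(V)+\dim V'.
$$

(2) $\gamma_n(V)=\kappa_n(V^\vee(-n))$.

*Proof.* (1) The functor $V\mapsto V_w$ is exact. Apply the snake lemma to $N^k$ and sum over $k$. This gives
$$
\kappa_n(V')\le\kappa_n(V)\le\kappa_n(V')+\kappa_n(V''),\qquad
\kappa_n(V'')\le\kappa_n(V)+\gamma_n(V').
$$
Different values of $k$ involve different weights, so $\kappa_n$ and $\gamma_n$ are at most the dimension.

(2) The weight $w$ part of $V^\vee(-n)$ is dual to $V_{2n-w}$. Hence the map $N^k$ for $V^\vee(-n)$ is, up to sign, the transpose of the map for $V$. ∎

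## 2. Sums of line bundles

Extracting a $k$-th root of a section of $P^{-k}$ adds $[P]-[P^k]$ to the class of the cotangent bundle. This is a smooth counterpart of Ferrand's doubling [Fe], which changes a conormal bundle in a similar way. Such terms can only be added, never subtracted, so we have to determine the monoid which they generate. In this section we write $P$ for the class $[P]$.

**Lemma 2.1.** *Let $B$ be a connected noetherian affine scheme, and let $M_1,\dots,M_r$ be line bundles on $B$ with $M_1+\dots+M_r=r$ in $K_0(B)$. Let $\Gamma\subset\operatorname{Pic}(B)$ be the subgroup which they generate, and $J\subset K_0(B)$ the subgroup generated by the elements $P-1$ with $P\in\Gamma$. Then every element of $J$ is a finite sum of elements $P-P^k$ with $P\in\Gamma$ and $k\ge1$.*

*Proof.* Let $R\subset K_0(B)$ be the subring generated by $\Gamma$. Then $J$ is the ideal of $R$ generated by the $M_i-1$. If $M_i$ is generated by $s$ global sections, their Koszul complex gives $(1-M_i^{-1})^s=0$. Therefore $J^c=0$ for some $c\ge1$, and $R$ is a finitely generated abelian group.

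**Claim 2.1.1.** *The elements $P-1$ generate $J$ as a monoid.*

Let $J_+$ be the monoid which they generate. We prove $1-P\in J_+$ by induction on the length of $P$ as a word in the $M_i^{\pm1}$. Suppose that $1-Q\in J_+$. Multiplying the given relation by $Q$, we obtain
$$
1-QM_j=\sum_{i\ne j}(QM_i-1)+r(1-Q)\in J_+ .
$$
The dual relation $\sum M_i^{-1}=r$ gives $1-QM_j^{-1}\in J_+$ in the same way. This proves the claim.

Let $S$ be the monoid generated by the elements $P-P^k$, and let $\psi^2$ be the second Adams operation. Since $(1-\psi^2)(P-1)=P-P^2$, the claim shows that $(1-\psi^2)J\subset S$.

The operation $\psi^2$ is a ring endomorphism, and $\psi^2(P-1)\equiv2(P-1)$ modulo $J^2$. So it acts on $J^i/J^{i+1}$ as multiplication by $2^i$, and $1-\psi^2$ is invertible on $J\otimes\mathbb Q$. As $J$ is finitely generated, there is an integer $e\ge1$ with
$$
eJ\subset(1-\psi^2)J\subset S.
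$$

Put $k=e\cdot c!$. For $1\le i<c$, the integer $\binom ki=\frac ki\binom{k-1}{i-1}$ is divisible by $e$. Hence
$$
P^k-1=\sum_{1\le i<c}\binom ki(P-1)^i\in eJ\subset S .
$$
It follows that $P-1=(P-P^k)+(P^k-1)\in S$ for all $P\in\Gamma$. By Claim 2.1.1, $S=J$. ∎

## 3. Parallelizing covering

Only the characteristic of $K$ matters in this section.

**Proposition 3.1.** *Let $U$ be a connected smooth affine variety of dimension $n$ over $K$. There is a finite surjective morphism $V\to U$ such that $V$ is connected and smooth and $\Omega^1_V$ is stably free.*

*Proof.* Choose a closed embedding $U\subset\mathbb A^r$, with conormal bundle $\mathcal C$. Then $[\mathcal C]+[\Omega^1_U]=r$. Let $F\to U$ be the fiber product of the complete flag bundles of $\mathcal C$ and $\Omega^1_U$, and let $t$ be its relative dimension.

The graded pieces $M_1,\dots,M_r$ of the two tautological flags satisfy $\sum[M_i]=r$. Let $\Gamma\subset\operatorname{Pic}(F)$ be the group which they generate. The bundle $\Omega^1_{F/U}$ is filtered by line bundles of the form $M_i\otimes M_j^{-1}$, so $[\Omega^1_F]$ is a sum of classes of elements of $\Gamma$. Since $U$ is affine, the Plücker and Segre maps give a closed embedding $F\subset\mathbb P^b\times U$ with $H=\mathcal O(1)|_F\in\Gamma$.

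We cut $F$ down to a smooth finite covering by a dimension count, as in Kresch and Vistoli [KV]. Fix an integer $d>n$.

**Claim 3.1.1.** *There are forms $g_1,\dots,g_t$ of degree $d$ on $\mathbb P^b_K$ such that, for each $j$, the scheme $F_j=F\cap\{g_1=\dots=g_j=0\}$ is smooth of pure dimension $n+t-j$, and all fibers of $F_j\to U$ are non-empty of pure dimension $t-j$.*

Assume that $F_{j-1}$ has been constructed, where $j\le t$. Let $Z$ be an irreducible component of a geometric fiber. As $\dim Z\ge1$, there are linear forms $x,y$ such that $x/y$ is a non-constant rational function on $Z$. The monomials $x^iy^{d-i}$ are then linearly independent on $Z$. So the forms of degree $d$ vanishing on $Z$ have codimension at least $d+1$.

Consider the pairs $(u,g)$ such that $g$ vanishes on a component of the fiber over $u$. They form a closed set, by semicontinuity of fiber dimension. Since $d+1>\dim U$, this set does not dominate the space of forms. Thus a general $g_j$ lowers the dimension of every component of every fiber by one. The fibers stay non-empty because they are projective of positive dimension. The divisor $F_j$ is smooth by Bertini's theorem. This proves the claim.

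Let $B_0$ be a connected component of $F_t$. It is finite over $U$ and has dimension $n$, so it is affine and surjects onto $U$. We have
$$
[\Omega^1_{B_0}]=[\Omega^1_F]|_{B_0}-t\,[H^{-d}]|_{B_0}.
$$
Therefore $n-[\Omega^1_{B_0}]$ lies in the group $J$ of Lemma 2.1, formed with the restrictions of the $M_i$. So we can write
$$
n-[\Omega^1_{B_0}]=\sum_{i=1}^s\bigl([P_i]-[P_i^{k_i}]\bigr).
$$

We now construct finite coverings $B_s\to\dots\to B_0$, omitting pull-backs from the notation. Suppose that $B_{i-1}$ is connected, smooth and affine. Then $P_i^{-k_i}$ is globally generated on it, and a general section $\sigma$ has a smooth, possibly empty, divisor. The hypersurface $z^{k_i}=\sigma$ in $\operatorname{Spec}\operatorname{Sym}(P_i)$ is smooth, and it is finite and flat over $B_{i-1}$. Let $B_i$ be one of its connected components.

The relative cotangent bundle of $\operatorname{Spec}\operatorname{Sym}(P_i)$ is $P_i$, and the conormal bundle of $B_i$ is $P_i^{k_i}$. Hence
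$$
[\Omega^1_{B_i}]=[\Omega^1_{B_{i-1}}]+[P_i]-[P_i^{k_i}].
$$
For $V=B_s$ we obtain $[\Omega^1_V]=n$. On an affine scheme, this means that $\Omega^1_V$ is stably free. ∎

**Corollary 3.2.** *For $V$ as in Proposition 3.1, there are $r\ge0$ and a morphism $\varphi:V\times\mathbb A^r\to\mathbb A^{n+r}$ which is étale along $V\times\{0\}$.*

*Proof.* The normal bundle of a closed embedding $V\subset\mathbb A^{n+r}$ is stably free. After adding coordinates, we may assume that it is free. Since $V$ is affine, a basis of it lifts to sections $\nu_1,\dots,\nu_r$ of $\mathcal O_V^{\,n+r}$. Set
$$
\varphi(v,t)=v+\sum_i t_i\nu_i(v).
$$
The differential of $\varphi$ is bijective at every point $(v,0)$. ∎

## 4. Smooth affine variety

Let $\pi$ be a uniformizer of $K$ and $\mathbb C_p$ the completion of $\bar K$. Let $\mathcal V$ be a flat affine $\mathcal O_K$-scheme of finite type whose generic fiber $V$ is smooth of pure dimension $n$. We denote its geometric special fiber by $\mathcal V_{\bar s}$ and set
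$$
\Psi_{\mathcal V}=R\Psi\,\mathbb Q_\ell[n].
$$
This is a perverse sheaf with an action of $\operatorname{Gal}(\bar K/K)$ [Il, §4]. It has a nilpotent operator $N:\Psi_{\mathcal V}\to\Psi_{\mathcal V}(-1)$, with monodromy filtration $M_\bullet$. Weights are defined by descending to the special fiber with a lift of Frobenius, and they do not depend on the lift [HZ, §1.1].

We use the following comparison theorems. The isomorphisms are canonical, hence Galois equivariant.

(a) The nearby cycles of $\mathcal V$ agree with those of its $\pi$-adic completion ([Be], [Hu1, Theorem 3.5.13]).

(b) If $W$ is the rigid generic fiber of this completion, then
$$
H^n_c(W_{\mathbb C_p},\mathbb Q_\ell)\simeq H^0_c(\mathcal V_{\bar s},\Psi_{\mathcal V}),
$$
where compact support is taken in Huber's sense ([Hu1, Theorem 5.7.6], [Hu2, Theorem 3.1]).

(c) If $W_0\subset W_1\subset\cdots$ are affinoid open subsets exhausting the analytification of $V$, then
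$$
\varinjlim_j H^n_c((W_j)_{\mathbb C_p},\mathbb Q_\ell)\simeq H^n_c(V_{\bar K},\mathbb Q_\ell)
$$
([Hu2, Proposition 2.1 and Theorem 4.1]).

**Lemma 4.1.** *Assume that $V$ admits a morphism $\varphi$ as in Corollary 3.2. Then $\operatorname{Gr}^M_j\Psi_{\mathcal V}$ is pure of weight $n+j$ for every $j$.*

*Proof.* The form $\varphi^*(dx_1\wedge\dots\wedge dx_{n+r})$ vanishes nowhere on $V\times\{0\}$. Hence it equals
$$
h(v,t)\,\omega\wedge dt_1\wedge\dots\wedge dt_r,
$$
where $\omega$ generates $\Omega^n_V$ and $h\in\mathcal O(V)[t_1,\dots,t_r]$ satisfies $h(v,0)=1$. Replacing $\varphi(v,t)$ by $\varphi(v,\pi^ct)$ with $c$ large, we may assume that
$$
h\in1+\pi\,\mathcal O(\mathcal V)[t_1,\dots,t_r].
$$
Multiplying $\varphi$ by a power of $\pi$ does not change $h$. So we may also assume that the coordinates of $\varphi$ lie in $\mathcal O(\mathcal V)[t_1,\dots,t_r]$.

Let $\mathfrak X$ be the $\pi$-adic completion of $\mathcal V\times\mathbb A^r$. The function $h$ is invertible on $\mathfrak X$. Thus $\varphi$ induces an étale morphism from the rigid generic fiber of $\mathfrak X$ to the closed unit polydisc. By the theorem of Hansen and Zavyalov and by (a), $\operatorname{Gr}^M_j\Psi_{\mathcal V\times\mathbb A^r}$ is pure of weight $n+r+j$.

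By smooth base change, $\Psi_{\mathcal V\times\mathbb A^r}=\mathrm{pr}^*\Psi_{\mathcal V}[r]$. The functor $\mathrm{pr}^*[r]$ is exact on perverse sheaves and commutes with $N$, so it preserves the monodromy filtration. Finally, a perverse sheaf $P$ is pure of weight $w$ if and only if $\mathrm{pr}^*P[r]$ is pure of weight $w+r$. ∎

**Proposition 4.2.** *Let $U$ be a smooth affine variety of pure dimension $n$ over $K$. Then $\kappa_n(H^n_c(U))=0$.*

*Proof.* We may assume that $U$ is connected. Let $V\to U$ be the covering of Proposition 3.1. It is finite and flat, so the trace map shows that $H^n_c(U)\to H^n_c(V)$ is injective. By Lemma 1.1, it suffices to treat $V$.

Embed $V$ in an affine space with coordinates $x_1,\dots,x_b$. Let $\mathcal V_j$ be its closure in $\operatorname{Spec}\mathcal O_K[\pi^jx_1,\dots,\pi^jx_b]$. The corresponding affinoids
$$
W_j=\{\,|x_1|,\dots,|x_b|\le|\pi|^{-j}\,\}
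$$
exhaust the analytification of $V$. We write $E_j=H^n_c((W_j)_{\mathbb C_p},\mathbb Q_\ell)\otimes\overline{\mathbb Q}_\ell$. By (b) and Lemma 4.1, it is a representation in the sense of §1.

**Claim 4.2.1.** *The kernel of $N^k$ on $E_j$ has weights at most $n+k-1$.*

Put $P=\Psi_{\mathcal V_j}$, and let $P_k$ be the kernel of $N^k:P\to P(-k)$ in the category of perverse sheaves. For any nilpotent operator, $\operatorname{Ker}N^k\subset M_{k-1}$ [De2, 1.6]. By Lemma 4.1, $P_k$ is therefore mixed of weights at most $n+k-1$.

The special fiber of $\mathcal V_j$ is affine. By Artin's theorem [BBD, 4.1], $H^i_c$ of a perverse sheaf on it vanishes for $i<0$. So $H^0_c$ is left exact, and (b) gives
$$
\operatorname{Ker}(N^k|E_j)=H^0_c\bigl((\mathcal V_j)_{\bar s},P_k\bigr)\otimes\overline{\mathbb Q}_\ell .
$$
The right side has weights at most $n+k-1$, by Deligne's theorem [De2, 3.3.1 and 6.2.3]. This proves the claim.

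Now let $x\in H^n_c(V)$ have weight $n+k$ and satisfy $N^kx=0$. By (c), $x$ is the image of some $x_j\in E_j$. Replacing $x_j$ by its component of weight $n+k$, we may assume that it has this weight. By (c) again, $N^kx_j=0$ after increasing $j$. Claim 4.2.1 gives $x_j=0$, and so $x=0$. ∎

## 5. Ample divisor and defect

We now return to projective varieties.

**Theorem 5.1.** *Let $X$ be a smooth projective variety of pure dimension $n$ over $K$, and $D$ an effective ample divisor on $X$. Then*
$$
\kappa_n(H^n(X))=\gamma_n(H^n(X))\le b_{n-1}(D)+b_n(D).
$$

*Proof.* The equality follows from Poincaré duality and Lemma 1.1 (2). The variety $U=X\setminus D$ is affine, and we have the exact sequence
$$
H^{n-1}(D)\to H^n_c(U)\to H^n(X)\to H^n(D).
$$
Let $I$ be the image of the middle map. Proposition 4.2 and Lemma 1.1 (1) give $\kappa_n(I)\le b_{n-1}(D)$. The same lemma gives $\kappa_n(H^n(X))\le\kappa_n(I)+b_n(D)$. ∎

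This bound is useful when $X$ has an ample divisor with much less cohomology than $X$ itself. Isogenies produce such divisors, through the classical numerical relation $[m]^*H\equiv m^2H$.

Let $a:X\to A$ be as in (2) of the Main Theorem, and fix a very ample line bundle $H$ on $A$. Let $p_m:X_m\to X$ and $a_m:X_m\to A$ be the projections. Then $p_m$ is étale of degree $m^{2g}$, $a_m$ is finite, and $[m]\circ a_m=a\circ p_m$. Intersecting successively with pull-backs of general members of $|H|$, we obtain
$$
X_m=Z_m^0\supset Z_m^1\supset\dots\supset Z_m^n .
$$
By Bertini's theorem, $Z_m^j$ is smooth of pure dimension $n-j$. For $j\ge1$ it is an ample divisor on $Z_m^{j-1}$.

**Lemma 5.2.** *For all $(i,j)\ne(n,0)$,*
$$
b_i(Z_m^j)=O(m^{2g-2}).
$$
*The implied constant depends only on $n$ and the numbers $(c_{n-i}(T_X)\cdot a^*H^i)$.*

*Proof.* Put $h=c_1(a^*H)$. Then $c_1(a_m^*H)\equiv m^{-2}p_m^*h$ and $T_{X_m}=p_m^*T_X$. The adjunction formula gives
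$$
e(Z_m^j)=m^{2g}\int_X c(T_X)\left(\frac{m^{-2}h}{1+m^{-2}h}\right)^{j}=O(m^{2g-2j}).
\tag{5.2.1}
$$

We use descending induction on $j$. For $j=n$, the only non-zero Betti number is $e(Z_m^n)$, and (5.2.1) applies.

Let $j<n$. The complement of $Z_m^{j+1}$ in $Z_m^j$ is smooth and affine, so its compactly supported cohomology vanishes in degrees below $n-j$. Hence
$$
b_i(Z_m^j)\le b_i(Z_m^{j+1})=O(m^{2g-2})\qquad(i<n-j).
$$
Poincaré duality gives the same estimate for $i>n-j$. If $j\ge1$, the estimate for $i=n-j$ then follows from (5.2.1). ∎

## 6. Proof of Main Theorem

(1) Let $D$ be an ample divisor along which $f$ is totally ramified. Put $U=X\setminus D$, $U'=f^{-1}(U)$ and
$$
Q^i=H^i(Y)/f^*H^i(X).
$$
The varieties $U$ and $U'$ are smooth and affine. Since $X$ and $Y$ are smooth, $f$ is flat. The trace map therefore gives a decomposition
$$
f_*\overline{\mathbb Q}_\ell=\overline{\mathbb Q}_\ell\oplus\mathcal F .
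$$
At a geometric point of $D$, the stalk of $f_*\overline{\mathbb Q}_\ell$ has dimension one. So $\mathcal F|_D=0$, and
$$
Q^i\simeq H^i(X_{\bar K},\mathcal F)=H^i_c(U_{\bar K},\mathcal F)
$$
is a direct summand of $H^i_c(U')$. Artin's theorem gives $Q^i=0$ for $i<n$, and Proposition 4.2 gives $\kappa_n(Q^n)=0$.

The Poincaré pairing of $Y$ restricts on $f^*H^*(X)$ to $\deg f$ times that of $X$, so this restriction is perfect. Hence the orthogonal complement of $f^*H^{2n-i}(X)$ in $H^i(Y)$ maps isomorphically onto $Q^i$. This complement is also dual to $Q^{2n-i}$, and so
$$
Q^i\simeq(Q^{2n-i})^\vee(-n).
$$
It follows that $Q^i=0$ for $i>n$. By Lemma 1.1 (2), it also follows that $\gamma_n(Q^n)=\kappa_n(Q^n)=0$. Thus $Q^n$ is monodromy-pure of weight $n$. The last assertion of (1) holds because $H^i(Y)\simeq H^i(X)\oplus Q^i$.

(2) Over $K(A[m])$, the action of $G=A[m](\bar K)$ on $X_m$ commutes with the Galois action. So
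$$
H^i(X_m)=\bigoplus_\chi H^i(X_m)_\chi
$$
is a decomposition into representations. Call $\chi$ *exceptional* if $H^i(X_m)_\chi\ne0$ for some $i\ne n$, or if $H^n(X_m)_\chi$ is not monodromy-pure of weight $n$.

Each exceptional character contributes at least $1$ to
$$
\sum_{i\ne n}b_i(X_m)+\kappa_n(H^n(X_m))+\gamma_n(H^n(X_m)).
$$
By Theorem 5.1, applied to the divisor $Z_m^1\subset X_m$, this number is at most
$$
\sum_{i\ne n}b_i(X_m)+2b_{n-1}(Z_m^1)+2b_n(Z_m^1).
$$
By Lemma 5.2, it is at most $Cm^{2g-2}$ for a constant $C$ of the required kind.

Finally, $G$ acts freely on $X_m$. By the Lefschetz fixed point formula, the virtual $G$-module $\sum(-1)^iH^i(X_m)$ is $e(X)$ times the regular representation. Hence $\dim H^n(X_m)_\chi=(-1)^ne(X)$ for every character $\chi$ which is not exceptional. ∎
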